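\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\Opt{\operatorname{Opt}}

\begin{document}

\title[Online speed scaling]{The optimal competitive ratio\\ in online speed scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the inequality between the $L^p$-norms
$(1<p<\infty)$ of the speeds of an online schedule and of an optimal
offline schedule for jobs with release times and deadlines. This
determines the optimal competitive ratio in the energy minimization
problem of F.~Yao, A.~Demers and S.~Shenker (1995). For deterministic
and randomized algorithms alike, the ratio equals
$(p-1)^{p-1}\min_{z>0}(e^z-1)z^{-p}$. For $p=3$ it is $2.814\ldots$,
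while the bounds of N.~Bansal, H.-L.~Chan, D.~Katz and K.~Pruhs (2012)
placed it between $2.46$ and about $6.7$. The proof adapts the method by
which V.I.~Kolyada compared the norms of the Hardy operator and its dual.
\end{abstract}

\maketitle

\section{Introduction and main results}

A {\it job} consists of a window $I_j=[r_j,d_j)$ and a size $w_j>0$. We
call $r_j$ its release time and $d_j$ its deadline. An {\it instance} is
a finite sequence of jobs, numbered so that $r_1\le\dots\le r_J$. A {\it
schedule} is a family of nonnegative measurable functions $s_j$ on $\R$
such that
$$
s_j=0\quad\mbox{outside}\quad I_j,\qquad \int_\R s_j(t)\,dt=w_j.
$$
Its {\it speed} is $s=\sum_j s_j$. For $1<p<\infty$, its {\it energy} is
$\|s\|_p^p$. Let $\Opt_p$ be the infimum of the energies of all schedules
of the given instance.

An {\it online algorithm} assigns a schedule to every instance in such a
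way that, for each $t$, the schedule up to time $t$ depends only on the
jobs with $r_j\le t$. The algorithm is {\it $C$-competitive} if
\begin{equation}\label{comp}
\|s\|_p^p\le C\Opt_p
\end{equation}
for all instances. For a randomized algorithm the instance is fixed in
advance, and the left-hand side is replaced by its expectation. This
model was introduced by Yao, Demers and Shenker \cite{YDS} to describe a
processor of variable speed. The exponents of main practical interest are
$p=2$ and $p=3$.

A first estimate comes from the Hardy operator and its dual,
$$
Hf(x)=\frac1x\int_0^x f(u)\,du,\qquad
H^*f(x)=\int_x^\infty\frac{f(u)}{u}\,du.
$$
Suppose for a moment that all work has the same deadline, let $x$ be the
time left until this deadline, and let the work arrive with density
$f(x)$. If each piece of work is spread evenly over its window, the speed
is $H^*f$. On the other hand, the speed $y$ of any schedule satisfies
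$Hy\ge Hf$. For $p\ge2$, Kolyada's sharp inequality
\cite[Theorem 1.1]{K} and Hardy's inequality \cite[Ch.~9]{HLP} give
\begin{equation}\label{easy}
\|H^*f\|_p\le(p-1)\|Hf\|_p\le (p-1)\|Hy\|_p\le p\|y\|_p.
\end{equation}
Thus, in this special situation, (\ref{comp}) holds with $C=p^p$.

Much smaller constants are possible, and for arbitrary deadlines. We
determine the smallest one.

\begin{teo}\label{Main1}
Let $1<p<\infty$ and
\begin{equation}\label{Cp}
C_p=(p-1)^{p-1}\min_{z>0}\frac{e^z-1}{z^p}.
\end{equation}
Then there is a deterministic $C_p$-competitive online algorithm. If
$C<C_p$, then no online algorithm, deterministic or randomized, is
$C$-competitive, even on instances in which all jobs have the same
deadline.
\end{teo}

In particular,
$$
C_2=1.544\ldots,\qquad C_3=2.814\ldots,\qquad
C_p\sim\frac{e^{p-1}}{p}\quad (p\to\infty).
$$

The best constant in (\ref{comp}) has been sought since \cite{YDS}; see
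the survey \cite{A}. The first competitive algorithm, with
$C=2^{p-1}p^p$ for $p\ge2$, was given in \cite{YDS}. Bansal, Kimbrel and
Pruhs \cite{BKP} proved that another algorithm proposed there is
$p^p$-competitive. With the help of inequalities of Hardy and Littlewood,
they also obtained a new algorithm with
\begin{equation}\label{bkp}
C=2\Big(\frac{p}{p-1}\Big)^pe^p.
\end{equation}
Bansal, Chan, Katz and Pruhs \cite{BCKP} gave an algorithm whose ratio is
about $2.4$ for $p=2$ and about $6.7$ for $p=3$. They also proved the
lower bound
\begin{equation}\label{bckp}
C\ge e^{p-1}/p,
\end{equation}
which is $1.359\ldots$ for $p=2$ and $2.463\ldots$ for $p=3$. To our
knowledge, these were the best available bounds. For large $p$, the
quotient of (\ref{bkp}) and (\ref{bckp}) is asymptotic to $2e^2p$.

The main idea of our proof is taken from \cite{K}. There the $p$th power
of a partial integral is differentiated, so that both $\|Hf\|_p^p$ and
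$\|H^*f\|_p^p$ become integrals against the input $f(x)\,dx$. One then
either compares the two integrands, or applies H\"older's inequality and
cancels a common factor. We use the first variant for the upper bound:
the offline and online energies are estimated by sums over the jobs,
(\ref{off}) and (\ref{on}), whose terms are proportional. We use the
second variant, through the identity (\ref{energy}), for the lower bound.

Several other ingredients have classical sources. The increments $\f_j$
below are those of Edmonds' greedy algorithm \cite{E}, and their
monotonicity is proved by the lattice argument of Topkis \cite{T}.
Averaging over a logarithmic range of speeds is in the spirit of
randomized doubling; see, e.g., \cite{CKNY}. The lower bound uses a
random instance, as in A.~Yao's principle \cite{Y}. This instance is
driven by a martingale which stops when it falls to a fixed fraction of
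its maximum, like the extremal martingales for Doob's inequality (cf.\
\cite{DG}).

Our algorithm depends on $p$ only through one parameter $\kappa$. The
upper bound in Theorem \ref{Main1} is the case $P(u)=u^p$, with the best
choice of $\kappa$, of the following statement.

\begin{teo}\label{Main2}
For every $\kappa>0$ there is a deterministic online algorithm with the
following property. Let $s$ be its speed, and let $y$ be the speed of any
schedule of the same instance. Then
\begin{equation}\label{convex}
\int_\R P(s(t))\,dt\le\int_0^\kappa e^{-\tau}\int_\R
P\Big(\frac{e^\tau y(t)}{\kappa}\Big)\,dt\,d\tau
\end{equation}
for every nondecreasing convex function $P$ on $[0,\infty)$ with
$P(0)=0$. In particular,
$\|s\|_\infty\le\kappa^{-1}e^\kappa\|y\|_\infty$.
\end{teo}

For $\kappa=1$ we obtain a single algorithm which is
$(e^{p-1}-1)/(p-1)$-competitive for all $p$ at once. It also has ratio
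$e$ for the maximal speed, which is optimal among deterministic
algorithms by \cite{BKP}.

\section{Proofs of main results}

{\it Proof of Theorem \ref{Main1}.} For $\kappa>0$, put
$$
C(\kappa)=\frac{e^{(p-1)\kappa}-1}{(p-1)\kappa^p}.
$$
The substitution $z=(p-1)\kappa$ shows that $C_p=\min C(\kappa)$. We have
$C'(\kappa)<0$ if and only if
\begin{equation}\label{sub}
\kappa<\frac{p}{p-1}\big(1-e^{-(p-1)\kappa}\big).
\end{equation}
The right-hand side is a bounded strictly concave function of $\kappa$
which vanishes at $0$ and has slope $p>1$ there. Hence (\ref{sub}) holds
exactly on an interval $(0,\kappa_0)$, it becomes an equality at
$\kappa_0$, and
\begin{equation}\label{value}
C_p=C(\kappa_0)=\frac{e^{(p-1)\kappa_0}}{p\,\kappa_0^{p-1}}.
\end{equation}

First we construct a $C(\kappa)$-competitive algorithm for each
$\kappa>0$. For a set $S$ of indices, write $w(S)=\sum_{j\in S}w_j$ and
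$I(S)=\bigcup_{j\in S}I_j$. Set
$$
\Phi(Q,\lambda)=\max_{S\subset Q}\big(w(S)-\lambda|I(S)|\big),
\qquad\lambda\ge0,
$$
where $S$ may be empty. We claim that for any index sets $Q,R$ and any
$0\le\lambda\le\mu$,
\begin{equation}\label{super}
\Phi(Q\cup R,\lambda)+\Phi(Q\cap R,\mu)\ge\Phi(Q,\lambda)+\Phi(R,\mu).
\end{equation}
Let $S\subset Q$ and $T\subset R$ attain the two maxima on the right.
Since $I(S\cap T)\subset I(S)\cap I(T)$, we have
$$
0\le|I(S\cup T)|-|I(S)|\le|I(T)|-|I(S\cap T)|.
$$
Therefore
$$
\lambda|I(S\cup T)|+\mu|I(S\cap T)|\le\lambda|I(S)|+\mu|I(T)|.
$$
Also, $w(S\cup T)+w(S\cap T)=w(S)+w(T)$. Using $S\cup T$ and $S\cap T$ on
the left of (\ref{super}), we obtain the claim.

Let $[j]=\{1,\dots,j\}$, $[0]=\emptyset$, and
$$
\f_j(\lambda)=\Phi([j],\lambda)-\Phi([j-1],\lambda).
$$
The function $\f_j$ depends only on the first $j$ jobs, so it is known at
time $r_j$. It is continuous and nonnegative, it vanishes for large
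$\lambda$, and $\f_j(0)=w_j$. By (\ref{super}) with $Q=[j-1]$ and
$R=[j]$, it is nonincreasing.

Now let $j\in S$, and apply (\ref{super}) with $\mu=\lambda$, $Q=[j-1]$,
$R=S\cap[j]$. This gives
$$
\f_j(\lambda)\ge\Phi(S\cap[j],\lambda)-\Phi(S\cap[j-1],\lambda).
$$
Summing over $j\in S$, we get
$\sum_{j\in S}\f_j(\lambda)\ge\Phi(S,\lambda)\ge w(S)-\lambda|I(S)|$.
Thus,
\begin{equation}\label{fit}
\sum_{j\in S}\big(w_j-\f_j(\lambda)\big)\le\lambda|I(S)|
\qquad\mbox{for every}\quad S.
\end{equation}

Let $y$ be the speed of an arbitrary schedule. Its integral over $I(S)$
is at least $w(S)$. Hence
\begin{equation}\label{excess}
\int_\R(y(t)-\lambda)_+\,dt\ge\Phi([J],\lambda)=\sum_j\f_j(\lambda).
\end{equation}
Since $u^p=p(p-1)\int_0^\infty\lambda^{p-2}(u-\lambda)_+\,d\lambda$ for
$u\ge0$, it follows that
\begin{equation}\label{off}
\Opt_p\ge p(p-1)\sum_j\int_0^\infty\lambda^{p-2}\f_j(\lambda)\,d\lambda.
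\end{equation}

We shall use the {\it earliest deadline rule}: at each moment, serve the
released unfinished job with the smallest deadline, breaking ties by
index. It is well known (see \cite{H}) that this rule meets all deadlines
provided that, for each interval $K$, the total size of the jobs with
windows in $K$ does not exceed the integral of the available speed over
$K$. Indeed, suppose that a deadline $d$ is missed. Let $[t,d)$ be the
longest interval at every moment of which some job with deadline at most
$d$ is released and unfinished. By maximality, all these jobs are
released in $[t,d)$. They occupy the processor throughout $[t,d)$ and are
not all completed, which contradicts the assumption.

For each $\lambda>0$, consider an auxiliary processor of constant speed
$\lambda$. At time $r_j$ it receives a job with window $I_j$ and size
$$
v_j(\lambda)=\f_j(e^{-\kappa}\lambda)-\f_j(\lambda).
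$$
It follows the earliest deadline rule and is idle when it has no work.
Since $0\le v_j(\lambda)\le w_j-\f_j(\lambda)$, inequality (\ref{fit})
shows that it meets all deadlines.

Let $\chi_j(t,\lambda)=1$ if this processor serves job $j$ at time $t$,
and let $\chi_j(t,\lambda)=0$ otherwise. The sizes $v_j$ are continuous
in $\lambda$, and the functions $\chi_j$ are Borel measurable. They
vanish for $t\notin I_j$ and for large $\lambda$, and
\begin{equation}\label{busy}
\int_\R\chi_j(t,\lambda)\,dt=\frac{v_j(\lambda)}{\lambda}.
\end{equation}
Our algorithm is defined by
\begin{equation}\label{alg}
s_j(t)=\frac1\kappa\int_0^\infty\chi_j(t,\lambda)\,d\lambda.
\end{equation}
These values depend only on the jobs released by time $t$. For $c>0$,
\begin{equation}\label{frul}
\int_c^\infty\frac{v_j(\lambda)}{\lambda}\,d\lambda
=\int_{e^{-\kappa}c}^{c}\frac{\f_j(\lambda)}{\lambda}\,d\lambda
=\int_0^\kappa\f_j(e^{-\tau}c)\,d\tau.
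\end{equation}
Letting $c\to0$ and using (\ref{busy}), we find that $\int_\R s_j=w_j$.
Thus, (\ref{alg}) is an online schedule.

Let $B_t$ be the set of all $\lambda$ for which the auxiliary processor
is busy at time $t$. Then $s(t)=|B_t|/\kappa$. Differentiating the $p$th
power of the function $\lambda\mapsto|B_t\cap(0,\lambda)|$, we have
$$
|B_t|^p=p\int_{B_t}|B_t\cap(0,\lambda)|^{p-1}\,d\lambda
\le p\sum_j\int_0^\infty\lambda^{p-1}\chi_j(t,\lambda)\,d\lambda.
$$
Integrate this in $t$ and use (\ref{busy}). We obtain
\begin{equation}\label{on}
\begin{aligned}
\|s\|_p^p&\le\frac{p}{\kappa^p}\sum_j\int_0^\infty
\lambda^{p-2}v_j(\lambda)\,d\lambda\\
&=\frac{p\,(e^{(p-1)\kappa}-1)}{\kappa^p}
\sum_j\int_0^\infty\lambda^{p-2}\f_j(\lambda)\,d\lambda.
\end{aligned}
\end{equation}
By (\ref{off}) and (\ref{on}), $\|s\|_p^p\le C(\kappa)\Opt_p$. The choice
$\kappa=\kappa_0$ proves the first assertion of the theorem.

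\vskip 6pt

We turn to the lower bound. Fix $\kappa\in(0,\kappa_0)$ and positive
integers $m$ and $N$. Put
$$
\theta=e^{\kappa/m},\qquad \ell_k=\theta^k,\qquad
\Delta_k=\ell_k-\ell_{k-1},\qquad \pi_k=\ell_k^{p-1}
\qquad(k\in\mathbb Z).
$$
We shall construct a random instance in which all deadlines are equal to
$1$, together with a random step function $g$ on $[0,1)$. We call $k$ the
{\it level} at time $t$ if $g(t)=\ell_k$.

The construction consists of rounds $n=0,1,\dots,\nu$, where $\nu\le N$
is random. Round $n$ begins at time $r_n=1-x_n$. Its data are numbers
$X_n(k)$, $k\le n$, such that
\begin{equation}\label{inv1}
1\ge\dots\ge X_n(n-1)\ge X_n(n)=x_n>0.
\end{equation}
(The point $1-X_n(k)$ is the moment since which the level has been at
least $k$.) We start with $x_0=1$ and $X_0(k)=1$ for all $k\le0$. At time
$r_n$ one job is released. Its size is
$$
w_0=\ell_{-m},\qquad w_n=\Delta_{n-m}X_n(n-m)\quad(n\ge1).
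$$
Set $\xi_n(n+1)=x_n$ and
$$
\xi_n(k)=\frac1{\ell_k}\sum_{i=n-m+1}^{k}\Delta_iX_n(i),
\qquad n-m\le k\le n.
$$
Along with (\ref{inv1}), we shall maintain the equality
\begin{equation}\label{inv2}
\xi_n(n)=x_n-w_n/\ell_n.
\end{equation}
Both conditions hold for $n=0$. They imply that
\begin{equation}\label{incr}
0=\xi_n(n-m)<\xi_n(n-m+1)<\dots<\xi_n(n)<x_n.
\end{equation}
Indeed, for $n-m<k\le n$ we have
$\ell_k\xi_n(k)=\ell_{k-1}\xi_n(k-1)+\Delta_kX_n(k)$, so $\xi_n(k)$ is a
proper convex combination of $\xi_n(k-1)$ and $X_n(k)$. If
$\xi_n(k)<x_n\le X_n(k)$, this forces $\xi_n(k-1)<\xi_n(k)$. Thus,
(\ref{incr}) follows by descending induction on $k$.

Round $n$ is made of {\it steps} at the successive levels $n,n-1,\dots$.
In the step at level $k$ we put
$$
g(t)=\ell_k\qquad\mbox{for}\quad 1-\xi_n(k+1)\le t<1-\xi_n(k).
$$
If $k=n-m$, this step ends at time $1$, and the construction stops with
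$\nu=n$. If $k>n-m$ and $n=N$, we pass to level $k-1$. If $k>n-m$ and
$n<N$, we toss an independent coin. With probability
\begin{equation}\label{prob}
\frac{\pi_k-\pi_{k-1}}{\pi_{n+1}-\pi_{k-1}}
\end{equation}
round $n+1$ begins, and otherwise we pass to level $k-1$.

Suppose that round $n+1$ begins after the step at level $j$, where
$n-m<j\le n$. Then we set $x_{n+1}=\xi_n(j)$ and
\begin{equation}\label{update}
X_{n+1}(k)=\begin{cases}X_n(k),& k\le j,\\
x_{n+1},& j<k\le n+1.\end{cases}
\end{equation}
Since $0<x_{n+1}<x_n$, condition (\ref{inv1}) is preserved. Moreover,
$X_{n+1}(k)\le X_n(k)$ for $k\le n$, with equality for $k\le n+1-m$. We
also have
\begin{equation}\label{rec}
\xi_{n+1}(k)=\min\{\xi_n(k),x_{n+1}\}-\frac{w_{n+1}}{\ell_k},
\qquad n+1-m\le k\le n+1.
\end{equation}
For $k\le j$ this holds because the sum defining $\xi_{n+1}(k)$ is the
sum defining $\xi_n(k)$ without its first term $w_{n+1}$, and
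$\xi_n(k)\le x_{n+1}$. For $k>j$ we have $\xi_n(k)>x_{n+1}$ and
$$
\ell_k\xi_{n+1}(k)=\ell_j\xi_n(j)-w_{n+1}+(\ell_k-\ell_j)x_{n+1}
=\ell_kx_{n+1}-w_{n+1}.
$$
Taking $k=n+1$ in (\ref{rec}), we get (\ref{inv2}) for the new round.
The construction is complete, and it has finitely many outcomes. Put
$w_n=0$ for $n<0$ and for $n>\nu$, and denote
$$
\Sigma_N=\E\sum_{n=0}^Nw_n\pi_n.
$$

We first show that
\begin{equation}\label{optupper}
\E\Opt_p\le p\,e^{-(p-1)\kappa}\,\Sigma_N.
\end{equation}
Write $X(k)=X_\nu(k)$. For $0\le n\le\nu$ we have $X(k)\le X_n(k)$ if
$k\le n$, with equality if $k\le n-m$. Set
$$
y(t)=\sum_{k\le\nu-m}\Delta_k\,\chi_{[1-X(k),1)}(t).
$$
This function is positive on $[0,1)$. Since
$\sum_{k\le-m}\Delta_k=w_0$, its integral equals $\sum_n w_n$.

Let $1\le n\le\nu$. Then $X(k)\ge x_n$ for $k<n-m$, and
$X(k)\le X_k(k)<x_n$ for $n<k\le\nu$. Therefore
$$
\begin{aligned}
\sum_{j\ge n}w_j-\int_{r_n}^1y(t)\,dt
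&=\sum_{k=n-m}^{\nu-m}\Delta_k\big(X(k)-x_n\big)_+-\ell_{n-m-1}x_n\\
&\le\sum_{k=n-m}^{n}\Delta_k\big(X_n(k)-x_n\big)-\ell_{n-m-1}x_n\\
&=w_n+\ell_n\xi_n(n)-\ell_nx_n=0,
\end{aligned}
$$
by (\ref{inv2}). Hence, if the jobs are served at speed $y$ in order of
release, none of them is started before its release time. So $y$ is the
speed of a schedule. Since $X(k)$ is nonincreasing in $k$,
$$
\begin{aligned}
\|y\|_p^p&=\sum_{k\le\nu-m}(\ell_k^p-\ell_{k-1}^p)X(k)\\
&\le p\sum_{k\le\nu-m}\pi_k\Delta_kX(k)
\le p\,\pi_{-m}\sum_{n}w_n\pi_n.
\end{aligned}
$$
As $\pi_{-m}=e^{-(p-1)\kappa}$, this proves (\ref{optupper}).

Next we find the distribution of $g$. We claim that
\begin{equation}\label{distr}
|\{t\in[0,1):g(t)\ge\ell_k\}|=\frac1{\ell_k}\sum_{n=k}^{k+m}w_n
\qquad(k\ge-m).
\end{equation}
Both sides vanish for $k>\nu$. Let $k\le\nu$, and put
$n_0=\max\{k,0\}$, $n_1=\min\{k+m,\nu\}$, and $b_n=x_n-\xi_n(k)$ for
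$n_0\le n\le n_1$. We add up the time spent at levels $\ge k$. There is
no such time before round $n_0$. In a round $n$ with $n_0\le n<n_1$, this
time equals
$$
x_n-\max\{\xi_n(k),x_{n+1}\}=b_n-b_{n+1}+\frac{w_{n+1}}{\ell_k},
$$
by (\ref{rec}). From the beginning of round $n_1$ onwards it equals
$b_{n_1}$. Indeed, either $n_1=\nu$, or $n_1=k+m$; in the second case
$b_{n_1}=x_{n_1}$ and the level never again falls below $k$. Finally,
$b_{n_0}=w_{n_0}/\ell_k$. This is (\ref{inv2}) if $k\ge0$, and it follows
from $\xi_0(k)=1-\ell_{-m}/\ell_k$ if $k<0$. Summation gives
(\ref{distr}).

Put $h=\ell_{-m-1}\in(0,1)$. Since $g\ge\ell_{-m}$, formula
(\ref{distr}) implies that, for $q\ge1$,
\begin{equation}\label{moments}
\begin{aligned}
\int_0^1g(t)^q\,dt
&=h^q+\sum_{k\ge-m}\frac{\ell_k^q-\ell_{k-1}^q}{\ell_k}
\sum_{n=k}^{k+m}w_n\\
&=h^q+\gamma_q\sum_nw_n\ell_n^{q-1},
\end{aligned}
\end{equation}
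where
$$
\gamma_q=(1-\theta^{-q})\sum_{i=0}^m\theta^{-i(q-1)}.
$$
As $m\to\infty$,
\begin{equation}\label{limits}
h\to e^{-\kappa},\qquad\gamma_1\to\kappa,\qquad
\gamma_p\to\frac p{p-1}\big(1-e^{-(p-1)\kappa}\big).
\end{equation}
By (\ref{sub}), we may assume that $m$ is so large that
$\gamma_p>\gamma_1$.

Now we express the relevant integrals in terms of the input. Let $G=g$ in
the rounds $n<N$. If round $N$ occurs, put $G=\ell_N$ throughout this
round, and regard the whole round as a single step. Thus, $G\ge g$.
Number the steps consecutively by $i=0,\dots,L$. To make $L$ nonrandom,
add empty steps at the end, in which the last level is repeated. Let
$M_i$ be the value of $G^{p-1}$ in step $i$, and let $\mathcal F_i$ be
the $\sigma$-algebra generated by $M_0,\dots,M_i$. By (\ref{prob}),
$(M_i)$ is a martingale, and $M_0=1$. The endpoints of step $i$, and all
jobs released before its end, are determined by $\mathcal F_i$.

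Let $z$ be a random integrable function on $[0,1)$ whose integral $z_i$
over step $i$ is $\mathcal F_i$-measurable for each $i$. Assume that
$\int_0^1z=a+b\sum_nw_n$ with constants $a$ and $b$. Then
\begin{equation}\label{energy}
\E\int_0^1G(t)^{p-1}z(t)\,dt=a+b\,\Sigma_N.
\end{equation}
To see this, put $u_i=bw_n$ if step $i$ opens round $n$, put $u_i=0$ for
the other steps, and add $a$ to $u_0$. The sums
$R_i=\sum_{l\le i}(u_l-z_l)$ are $\mathcal F_i$-measurable, and $R_L=0$.
Summation by parts gives
$$
\sum_{i=0}^LM_i(u_i-z_i)=-\sum_{i=1}^LR_{i-1}(M_i-M_{i-1}).
$$
The right-hand side has expectation zero, and (\ref{energy}) follows.

By (\ref{moments}) with $q=1$, we may apply (\ref{energy}) to $z=g$, with
$a=h$ and $b=\gamma_1$. We have $g^p\le G^{p-1}g\le G^p$, and $G$ differs
from $g$ only in round $N$. Using (\ref{moments}) with $q=p$, we obtain
\begin{equation}\label{chain}
h^p+\gamma_p\Sigma_N\le h+\gamma_1\Sigma_N
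\le\E\int_0^1G^p\,dt\le h^p+\gamma_p\Sigma_N+\e_N,
\end{equation}
where $\e_N$ is the expectation of the variable equal to $\ell_N^px_N$ if
round $N$ occurs, and to zero otherwise.

The distribution of $w_n$ is the same for all $N\ge n$. Hence the numbers
$\Sigma_N$ are the partial sums of one series with nonnegative terms. The
first inequality in (\ref{chain}) shows that
$$
\Sigma_N\le\Sigma:=\frac{h-h^p}{\gamma_p-\gamma_1},
$$
so the series converges. Since $x_N\le X_N(N-m)=w_N/\Delta_{N-m}$, it
follows that
$$
\e_N\le\frac{\theta^{m+1}}{\theta-1}\,(\Sigma_N-\Sigma_{N-1})\to0
\qquad(N\to\infty).
$$
Returning to (\ref{chain}), we conclude that
\begin{equation}\label{conv}
\Sigma_N\to\Sigma,\qquad
\E\int_0^1G^p\,dt\to h^p+\gamma_p\Sigma\qquad(N\to\infty).
\end{equation}

Finally, let $s$ be the speed of a $C$-competitive online algorithm on
our random instance. If the algorithm is deterministic, then $z=s$
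satisfies the assumptions of (\ref{energy}) with $a=0$ and $b=1$. If it
is randomized, this is true for each outcome of its random choices, and
we average over them. By H\"older's inequality and (\ref{optupper}),
$$
\begin{aligned}
\Sigma_N^p=\Big(\E\int_0^1G^{p-1}s\,dt\Big)^p
&\le\E\|s\|_p^p\,\Big(\E\int_0^1G^p\,dt\Big)^{p-1}\\
&\le Cp\,e^{-(p-1)\kappa}\,\Sigma_N\Big(\E\int_0^1G^p\,dt\Big)^{p-1}.
\end{aligned}
$$
Cancel the factor $\Sigma_N$ and let $N\to\infty$. By (\ref{conv}),
$$
C\ge\frac{e^{(p-1)\kappa}}{p}
\Big(\gamma_p+\frac{h^{p-1}}{1-h^{p-1}}(\gamma_p-\gamma_1)\Big)^{1-p}.
$$
Let $m\to\infty$, and then let $\kappa$ increase to $\kappa_0$. By
(\ref{limits}), and since (\ref{sub}) is an equality at $\kappa_0$, both
$\gamma_1$ and $\gamma_p$ tend to $\kappa_0$, while $h$ tends to
$e^{-\kappa_0}<1$. Therefore
$$
C\ge\frac{e^{(p-1)\kappa_0}}{p\,\kappa_0^{p-1}}.
$$
By (\ref{value}), this means that $C\ge C_p$. The theorem is proved.

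\vskip 8pt

\begin{rem}
Our definition of a schedule allows several jobs to share the processor,
while in \cite{YDS} one job is served at a time, with interruptions
allowed. This makes no difference. Given an online schedule with speed
$s$, apply the earliest deadline rule with available speed $s$. As shown
above, all deadlines are met. The resulting schedule is online, serves
one job at a time, and uses no more energy.
\end{rem}

\begin{rem}
The algorithm (\ref{alg}) pays its full ratio already on one job. Let
$I_1=[0,1)$ and $w_1=1$. Then $\Opt_p=1$ and
$\f_1(\lambda)=(1-\lambda)_+$. A direct computation gives
$$
s(t)=\frac1{\kappa(t+e^{-\kappa})}\quad\mbox{for}\quad
0\le t<1-e^{-\kappa},
$$
and $s(t)=0$ otherwise. Thus, $\|s\|_p^p=C(\kappa)$.
\end{rem}

{\it Proof of Theorem \ref{Main2}.} We use the algorithm (\ref{alg}).
Every admissible function $P$ has the form
$$
P(u)=\int_{[0,\infty)}(u-c)_+\,d\mu(c)
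$$
with a nonnegative measure $\mu$. So it suffices to prove (\ref{convex})
for $P(u)=(u-c)_+$. If $c=0$, both sides are equal to $\sum_jw_j$. Let
$c>0$. Since $s(t)=|B_t|/\kappa$, we have
$$
(s(t)-c)_+\le\frac1\kappa\,|B_t\cap(\kappa c,\infty)|.
$$
Integrating in $t$ and applying (\ref{busy}), (\ref{frul}) and
(\ref{excess}), we get
$$
\begin{aligned}
\int_\R(s(t)-c)_+\,dt
&\le\frac1\kappa\sum_j\int_0^\kappa\f_j(e^{-\tau}\kappa c)\,d\tau\\
&\le\frac1\kappa\int_0^\kappa\int_\R
\big(y(t)-e^{-\tau}\kappa c\big)_+\,dt\,d\tau\\
&=\int_0^\kappa e^{-\tau}\int_\R
\Big(\frac{e^\tau y(t)}{\kappa}-c\Big)_+\,dt\,d\tau.
\end{aligned}
$$
This proves (\ref{convex}). If $y$ is bounded, the last expression
vanishes for $c=\kappa^{-1}e^\kappa\|y\|_\infty$, which gives the
estimate of $\|s\|_\infty$.

\begin{thebibliography}{99}

\bibitem{A} S. Albers, {\it Energy-efficient algorithms}, Comm. ACM
{\bf 53} (2010), no.~5, 86--96.

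\bibitem{BCKP} N. Bansal, H.-L. Chan, D. Katz and K. Pruhs, {\it Improved
bounds for speed scaling in devices obeying the cube-root rule}, Theory
Comput. {\bf 8} (2012), 209--229.

\bibitem{BKP} N. Bansal, T. Kimbrel and K. Pruhs, {\it Speed scaling to
manage energy and temperature}, J. ACM {\bf 54} (2007), no.~1, Art.~3.

\bibitem{CKNY} M. Chrobak, C. Kenyon, J. Noga and N.E. Young, {\it
Incremental medians via online bidding}, Algorithmica {\bf 50} (2008),
455--478.

\bibitem{DG} L.E. Dubins and D. Gilat, {\it On the distribution of maxima
of martingales}, Proc. Amer. Math. Soc. {\bf 68} (1978), 337--338.

\bibitem{E} J. Edmonds, {\it Submodular functions, matroids, and certain
polyhedra}, in: Combinatorial Structures and their Applications, Gordon
and Breach, New York, 1970, 69--87.

\bibitem{HLP} G.H. Hardy, J.E. Littlewood and G. P\'olya, {\it
Inequalities}, 2nd ed., Cambridge University Press, 1952.

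\bibitem{H} W.A. Horn, {\it Some simple scheduling algorithms}, Naval
Res. Logist. Quart. {\bf 21} (1974), 177--185.

\bibitem{K} V.I. Kolyada, {\it Optimal relations between $L^p$-norms for
the Hardy operator and its dual}, arXiv preprint, June 2012.

\bibitem{T} D.M. Topkis, {\it Minimizing a submodular function on a
lattice}, Oper. Res. {\bf 26} (1978), 305--321.

\bibitem{Y} A.C. Yao, {\it Probabilistic computations: toward a unified
measure of complexity}, Proc. 18th IEEE Symp. on Foundations of Computer
Science, 1977, 222--227.

\bibitem{YDS} F. Yao, A. Demers and S. Shenker, {\it A scheduling model
for reduced CPU energy}, Proc. 36th IEEE Symp. on Foundations of Computer
Science, 1995, 374--382.

\end{thebibliography}

\end{document}
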